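\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage[headings]{fullpage}

\numberwithin{equation}{section}
\def\RR{{\mathbb R}}
\def\MM{{\mathbb M}}
\def\ZZ{{\mathbb Z}}
\def\eps{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Homogenized energies of a single hyperelastic material]{Every frame-indifferent quasiconvex energy with a natural state is a limit of homogenized two-phase composites}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the energies that periodic homogenization can produce from a single hyperelastic material. In every dimension $N\geq2$, the closure of the homogenized densities of mixtures of a stiff and a soft multiple of the material is the set of all nonnegative frame-indifferent quasiconvex functions that vanish at the identity. Applications to polyconvex integrands and to porous solids without interpenetration are included.
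\end{abstract}

\maketitle

\section{Introduction}

Let $N\geq2$ be an integer, let $p>1$, let $\Omega\subset\RR^N$ be a bounded Lipschitz domain and let $\MM$ be the space of real $N\times N$ matrices. Take a Carath\'eodory integrand $L:\RR^N\times\MM\to[0,\infty[$ which is $\ZZ^N$-periodic in its first variable and has $p$-growth, i.e.,
\begin{equation}\label{growth}
\alpha|\xi|^p-\beta\leq L(x,\xi)\leq\beta(1+|\xi|^p)
\end{equation}
for some $\alpha,\beta>0$. By a theorem of Braides and M\"uller (see \cite{Br85,Mu}), the integrals
\begin{equation}\label{Et}
E_t(u):=\int_\Omega L(tx,\nabla u(x))dx
\end{equation}
$\Gamma$-converge as $t\to\infty$ to $\int_\Omega L_{\rm hom}(\nabla u)dx$, where
\begin{equation}\label{cell}
L_{\rm hom}(\xi):=\inf_{k\geq1}\inf\left\{\fint_{kY}L(x,\xi+\nabla w)dx:w\in W^{1,p}_{\rm loc}(\RR^N;\RR^N)\hbox{ is $k\ZZ^N$-periodic}\right\}
\end{equation}
and $Y:=]0,1[^N$. Anza Hafsa and Mandallena \cite{AHM} studied such limits in metric measure spaces. Their motivation, shared with \cite{BBS,Zhi}, is that a measure can represent an elastic structure. The material is then a fixed stored energy $W$, the design is a measure $\mu$, and the energy is $\int W(\nabla u)d\mu$. Homogenization theorems lead from the design to the effective energy. This paper is about the converse question: \emph{which effective energies can be reached from one material?}

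We answer it with the simplest measures, $\mu=a\,dx$ with $a$ periodic, positive and two-valued. Three restrictions on $(aW)_{\rm hom}$ are evident. It is quasiconvex in the sense of Morrey \cite{Mo}, it is frame-indifferent, and it attains its minimum $0$ at the identity if $W$ does. We prove that, up to closure, there is no other restriction, whatever the material $W$.

In linear elasticity the corresponding question has a classical answer. Milton and Cherkaev \cite{MC} showed that every positive definite elasticity tensor is obtained from a sufficiently stiff and a sufficiently soft isotropic phase. Camar-Eddine and Seppecher \cite{CS} determined the closure of the linear elasticity functionals in dimension three. At finite strain, Milton \cite{Mil} characterized the zero-energy paths of periodic structures of rigid bars and pivots with one degree of freedom. It is also known, through examples, that homogenization can destroy strict ellipticity (see \cite{GMT}) and Ball's polyconvexity (see \cite{Ball,Br94,Bar}). These examples leave open how large the class generated by polyconvex materials is. We know of no earlier description of the attainable energies at finite strain.

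The idea that bars and pivots can compute goes back to Kempe \cite{Kem} (see also \cite{KM}) and is used in \cite{Mil}. We need no universality theorem for linkages, because our structure consults a table instead of evaluating a formula. We triangulate $\RR^N$ and attach to each simplex a rigid \emph{template}. The template carries, at widely separated sites, one copy of each shape that the simplex is allowed to take. Pairs of hinged bars force the simplex into one of these sites. A thin elastic string measures how far away the site is, and the distances are chosen so that the string stores the prescribed energy. Quasiconvexity of the target energy then shows that no nonperiodic choice of sites does better.

\medskip

Section 2 contains the statements: the closure theorem (Theorem \ref{Closure} and Corollary \ref{Gamma}), the density of homogenized polyconvex integrands (Theorem \ref{Poly}) and a version for porous solids with injective deformations (Theorem \ref{Porous}). They all come from the construction behind Theorem \ref{Real}. The tools are collected in Section 3. The construction is carried out in Section 4, and the other results are deduced from it in Section 5.

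\subsubsection*{Notation} We write $B_r(x)$ for the open ball of center $x$ and radius $r$, $|\xi|$ for the Frobenius norm, $I$ for the identity matrix and $\fint$ for a mean value. ``Periodic'' means $\ZZ^N$-periodic. A \emph{rigid motion} is a map $x\mapsto Rx+c$ with $R\in SO(N)$. A function $g$ on $\MM$ is \emph{frame-indifferent} if $g(R\xi)=g(\xi)$ for all $R\in SO(N)$ and all $\xi\in\MM$.

\section{Main results}

\subsection{The closure theorem}
Throughout, the material is a frame-indifferent function $W:\MM\to[0,\infty]$ such that, for some $c>0$,
\begin{equation}\label{H1}
W(I)=0\quad\hbox{and}\quad W(\xi)\geq c\dist^p(\xi,SO(N))\ \hbox{ for all }\xi\in\MM.
\end{equation}
We use one of the following two further assumptions:
\begin{align}
&W\hbox{ is continuous and }W(\xi)\leq C(1+|\xi|^p)\hbox{ for some }C>0;\label{H2}\\
&W\hbox{ is finite and continuous on }\{\det>0\}\hbox{ and }W=\infty\hbox{ on }\{\det\leq0\}.\label{H3}
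\end{align}
Let $\mathcal Q$ be the set of all frame-indifferent quasiconvex functions $g:\MM\to[0,\infty[$ with $g(I)=0$. No growth condition is imposed on the elements of $\mathcal Q$. By a \emph{two-phase coefficient} we mean a periodic function $a:\RR^N\to]0,\infty[$ which is constant on an open set and on its complement.

\begin{theorem}\label{Closure}
Let $N\geq2$ and assume \eqref{H1} and \eqref{H2}. For $g:\MM\to\RR$ the following are equivalent:
\begin{enumerate}
\item[\rm(a)] there are two-phase coefficients $a_n$ such that $(a_nW)_{\rm hom}\to g$ locally uniformly;
\item[\rm(b)] $g\in\mathcal Q$.
\end{enumerate}
\end{theorem}

In the next statement the functionals are extended by $\infty$ outside $W^{1,p}(\Omega;\RR^N)$.

\begin{corollary}\label{Gamma}
Assume \eqref{H1} and \eqref{H2}, and let $g\in\mathcal Q$ have $p$-growth. There are two-phase coefficients $a_n$ and numbers $t_n\to\infty$ such that
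$$
\Gamma(L^p)\hbox{-}\lim_{n\to\infty}\int_\Omega a_n(t_nx)W(\nabla u)dx=\int_\Omega g(\nabla u)dx.
$$
\end{corollary}

\subsection{Polyconvex integrands}
For $p>N$ the function
\begin{equation}\label{Wp}
W(\xi):=\frac Np\left(\frac{|\xi|^2}N\right)^{p/2}-\det\xi+1-\frac Np
\end{equation}
is isotropic and polyconvex, and it satisfies \eqref{H1} and \eqref{H2} (see Section 5). So mixtures of two multiples of one isotropic polyconvex energy are already dense in $\mathcal Q$. With a third phase, the restrictions that define $\mathcal Q$ can be dropped.

\begin{theorem}\label{Poly}
Let $p>N\geq2$. Every quasiconvex function $g:\MM\to[0,\infty[$ is a locally uniform limit of functions $(L_n)_{\rm hom}$, where each $L_n$ is a periodic integrand with $p$-growth which is polyconvex in $\xi$ and consists of three phases.
\end{theorem}

\subsection{Porous solids without interpenetration}
Assumption \eqref{H2} allows matter to overlap. When the soft phase is replaced by void and $N\geq3$, this can be avoided. Let $D\subset\RR^N$ be a periodic open set. Denote by $\mathcal A_k(D,\xi)$ the class of maps $u\in W^{1,1}_{\rm loc}(D;\RR^N)$ with $u(x+kz)=u(x)+k\xi z$ for all $z\in\ZZ^N$, and set
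$$
W_D(\xi):=\inf_{k\geq1}\inf\left\{\frac1{k^N}\int_{D\cap kY}W(\nabla u)dx:u\in\mathcal A_k(D,\xi)\right\}.
$$
Let $W_D^{\rm inj}\geq W_D$ be given by the same formula with $u$ also required to be injective and locally bi-Lipschitz.

\begin{theorem}\label{Porous}
Let $N\geq3$ and assume \eqref{H1} and \eqref{H3}. Let $g:\MM\to[0,\infty]$ be the supremum of a family of elements of $\mathcal Q$. Let $A_1,\dots,A_J$ be matrices with positive determinant at which $g$ is finite, and let $\eps>0$. Then there are a connected periodic open set $D$ and $\lambda>0$ such that
$$
g(A_j)-\eps\leq\lambda W_D(A_j)\leq\lambda W^{\rm inj}_D(A_j)\leq g(A_j)+\eps\quad\hbox{for all }j.
$$
\end{theorem}

For instance, $W$ can be the compressible neo-Hookean energy $|\xi|^2-N-2\log\det\xi$, with $p=2$. The target $g$ can be any nonnegative frame-indifferent energy with $g(I)=0$ which is a lower semicontinuous convex function of the minors. Indeed, such a $g$ is the supremum of the functions $\max_{R\in SO(N)}\max\{h(R\xi),0\}$, where $h\leq g$ is affine in the minors, and these functions belong to $\mathcal Q$.

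\subsection{The realization theorem}
The results above rest on the following statement.

\begin{theorem}\label{Real}
Assume \eqref{H1}, and either \eqref{H2}, or \eqref{H3} and $N\geq3$. Let $g\in\mathcal Q$ satisfy $g(\xi)\leq C(1+|\xi|^p)$ and let $\eps\in]0,1[$. Let $A_0=I,A_1,\dots,A_J$ be invertible matrices, with positive determinant in the case \eqref{H3}. Then there are a connected periodic open set $D$ and $\lambda>0$ such that:
\begin{enumerate}
\item[\rm(a)] $g(\xi)\leq(1+\eps)\lambda W_D(\xi)+2\eps$ for all $\xi\in\MM$;
\item[\rm(b)] for each $j$ there is $u_j\in\mathcal A_1(D,A_j)$ with $\lambda\int_{D\cap Y}W(\nabla u_j)dx\leq g(A_j)+4\eps$.
\end{enumerate}
Under \eqref{H2}, $u_j$ is the restriction of a Lipschitz element of $\mathcal A_1(\RR^N,A_j)$. Under \eqref{H3}, $u_j$ is injective and locally bi-Lipschitz.
\end{theorem}

\begin{remark}
As in \cite{MC,CS}, the contrast between the phases is unbounded along the approximating sequences, and nothing is claimed for a fixed contrast. The convergence does not control derivatives, so the linear results are not contained in ours. Formula \eqref{cell} describes global minimizers, and the states of our structures need not be joined by paths of low energy. Theorem \ref{Porous} concerns the cell formulas at finitely many matrices; we do not prove a $\Gamma$-convergence theorem under \eqref{H3}.
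\end{remark}

\section{Auxiliary results}

\subsection{Quasiconvexity and homogenization}
A continuous function $g:\MM\to\RR$ is quasiconvex if $g(\xi)\leq\fint_{kY}g(\xi+\nabla w)dx$ for all $\xi\in\MM$, all $k\geq1$ and all $k\ZZ^N$-periodic Lipschitz maps $w$. Such a function is convex in each entry of $\xi$. If $h\geq0$ is continuous, the largest quasiconvex function below $h$ is $Qh(\xi)=\inf_w\int_Yh(\xi+\nabla w)dx$, with $w$ periodic and Lipschitz (see \cite[Chapters 5 and 6]{Dac}).

\begin{theorem}[{\cite{Br85,Mu}, \cite[Chapter 14]{BD}}]\label{BM}
Under \eqref{growth}, the function $L_{\rm hom}$ in \eqref{cell} is quasiconvex and has $p$-growth, and the functionals \eqref{Et} $\Gamma(L^p)$-converge to $\int_\Omega L_{\rm hom}(\nabla u)dx$.
\end{theorem}

The next lemma uses the truncation argument of Zhang \cite{Zha}.

\begin{lemma}\label{Trunc}
Let $g:\MM\to[0,\infty[$ be quasiconvex with $g(I)=0$, and let $R\geq|I|$. There are quasiconvex functions $g_n$, with $g_n(I)=0$ and $0\leq g_n\leq C_n(1+|\xi|^p)$, which converge to $g$ uniformly on $K:=\{|\xi|\leq R\}$. If $g\in\mathcal Q$ then $g_n\in\mathcal Q$.
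\end{lemma}

\begin{proof}[\bf Proof of Lemma \ref{Trunc}]
Let $\pi$ be the radial projection onto $K$. Set $h_n:=g\circ\pi+n\dist^p(\cdot,K)$ and $g_n:=Qh_n$. The sequence $g_n$ increases and $g_n\leq g$ on $K$. By Dini's theorem, only the pointwise convergence on $K$ needs proof.

Fix $\xi\in K$ and take periodic Lipschitz maps $w_n$ with $\int_Yh_n(\xi+\nabla w_n)dx\leq g_n(\xi)+1/n$. Then $d_n:=\dist(\xi+\nabla w_n,K)\to0$ in $L^p(Y)$ and $|\nabla w_n|\leq2R+d_n$. Hence the part of $Y$ where the maximal function of $|\nabla w_n|$ exceeds $3R$ has measure tending to $0$. Outside that set, $w_n$ coincides with a periodic map $\tilde w_n$ whose Lipschitz constant is bounded independently of $n$. Therefore
$$
g(\xi)\leq\int_Yg(\xi+\nabla\tilde w_n)dx=\int_Yg(\pi(\xi+\nabla w_n))dx+o(1)\leq g_n(\xi)+o(1).\qedhere
$$
\end{proof}

\subsection{Geometric rigidity}
Since $p>1$, we can fix $q<\infty$ such that
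\begin{equation}\label{q}
\frac1p-\frac1N<\frac1q<\frac{N-1}{Np}.
\end{equation}

\begin{lemma}\label{Rig}
Let $G$ be a connected finite union of bounded convex open sets. There is $C>0$ such that every $u\in W^{1,p}(G;\RR^N)$ satisfies
$$
\|u-\rho\|_{L^q(G)}\leq C\|\dist(\nabla u,SO(N))\|_{L^p(G)}\quad\hbox{and}\quad\|u-\rho'\|_{L^q(G)}\leq C\|\nabla u-I\|_{L^p(G)}
$$
for some rigid motion $\rho$ and some translation $\rho'$.
\end{lemma}

\begin{proof}[\bf Proof of Lemma \ref{Rig}]
On a bounded Lipschitz domain there is $R\in SO(N)$ with $\|\nabla u-R\|_{L^p}\leq C\|\dist(\nabla u,SO(N))\|_{L^p}$. This is the theorem of Friesecke, James and M\"uller \cite{FJM}; for $1<p<\infty$ see \cite[\S2.4]{CoS}. Together with the Sobolev--Poincar\'e inequality it gives the lemma on each convex piece. The affine maps associated with two overlapping pieces are close on the overlap, hence on $G$.
\end{proof}

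\subsection{Strings}
We use the relaxed energy of an elastic string, due to Acerbi, Buttazzo and Percivale \cite{ABP}. Let $b\neq0$, $\ell:=|b|$ and $e:=b/\ell$. For $t\geq1$ put $\underline W(t):=\inf\{W(\xi):\xi e=te\}$, which is finite under \eqref{H2} or \eqref{H3}. Let $\phi$ be the convex envelope of $\underline W$ on $[1,\infty[$, extended by $0$ to $[0,1]$, and set $\psi_b(t):=\ell\phi(t/\ell)$.

\begin{lemma}\label{String}
\begin{enumerate}
\item[\rm(a)] The function $\psi_b$ is continuous, vanishes on $[0,\ell]$, and increases strictly to $\infty$ on $[\ell,\infty[$.
\item[\rm(b)] Let $Z$ be a right circular cylinder with axis parallel to $e$, length $\ell'\leq\ell$ and cross-section of measure $S$. Let $u\in W^{1,p}(Z;\RR^N)$, and let $\Delta$ be the difference of its mean values on the two end faces. Then $\int_ZW(\nabla u)dx\geq S\psi_b(|\Delta|)$.
\item[\rm(c)] Let $t>\ell$, $|f|=1$ and $\delta>0$. There are $\ell_1,\ell_2>0$, $s_1,s_2\geq1$ and $\xi_1,\xi_2\in\MM$ such that $\xi_ie=s_if$ and
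$$
\ell_1+\ell_2=\ell,\qquad\ell_1s_1+\ell_2s_2=t,\qquad\ell_1W(\xi_1)+\ell_2W(\xi_2)\leq\psi_b(t)+\delta.
$$
\end{enumerate}
\end{lemma}

\begin{proof}[\bf Proof of Lemma \ref{String}]
By \eqref{H1} we have $\phi(1)=0$ and $\phi(t)\geq c(t-1)^p$ for $t\geq1$. So $\phi$ is finite, convex and nondecreasing on $[0,\infty[$, and (a) follows. Frame indifference gives $W(\xi)\geq\phi(|\xi e|)$. By Jensen's inequality, $\int_ZW(\nabla u)dx\geq S\ell'\phi(|\Delta|/\ell')$. This is at least $S\ell\phi(|\Delta|/\ell)$ because $\phi$ is convex and $\phi(0)=0$, which proves (b). In one variable the convex envelope is an infimum over convex combinations of two values. This and frame indifference give (c).
\end{proof}

\subsection{Joints}

\begin{lemma}\label{Joint}
Let $N\geq3$. Let $C_1,\dots,C_m$ be closed convex circular cones with vertex $0$, and let $M_1,\dots,M_m$ be matrices with positive determinant. Assume that the cones $C_i$ meet only at $0$, and that so do the cones $M_iC_i$. Then there is a bi-Lipschitz homeomorphism $H$ of $\RR^N$ such that $H(x)=M_ix$ on $C_i$ and $\nabla H$ takes its values in a compact subset of $\{\det>0\}$.
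\end{lemma}

\begin{proof}[\bf Proof of Lemma \ref{Joint}]
The maps $\omega\mapsto M_i\omega/|M_i\omega|$ are orientation-preserving embeddings of the disjoint discs $C_i\cap S^{N-1}$ into $S^{N-1}$, with disjoint images. Since $N-1\geq2$, the disc theorem (see \cite[Chapter 8, \S3]{Hir}) extends them to one orientation-preserving diffeomorphism $h$ of the sphere. Take a smooth function $\chi>0$ on the sphere which equals $|M_i\omega|$ on the $i$-th disc, and set $H(t\omega):=t\chi(\omega)h(\omega)$ for $t\geq0$.
\end{proof}

\section{Proof of the realization theorem}

We prove Theorem \ref{Real} in five steps. The first two concern an ideal linkage. The last three turn it into an elastic body.

\medskip

\paragraph{\bf Step 1: the linkage of one simplex}
A \emph{linkage} is a set of points of $\RR^N$, called \emph{joints}, together with a family of finite sets of joints, called \emph{bodies}. Given $\eta\geq0$, a map $v$ from the joints to $\RR^N$ is an \emph{$\eta$-realization} if, for each body, there is a rigid motion $\rho$ with $|v-\rho|\leq\eta$ on that body.

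To put a \emph{link} between two joints $x$ and $x'$ is to add a new joint $y$, the \emph{elbow}, and the two bodies $\{x,y\}$ and $\{y,x'\}$, the \emph{bars}. The \emph{range} of the link is $(\ell^-,\ell^+)$, where $\ell^\pm:=\big||x-y|\pm|y-x'|\big|$. Every $\eta$-realization satisfies
\begin{equation}\label{link}
\ell^--4\eta\leq|v(x)-v(x')|\leq\ell^++4\eta.
\end{equation}
Conversely, if $\ell^-<|v(x)-v(x')|<\ell^+$, the positions $v(y)$ which preserve the lengths of both bars form a sphere of dimension $N-2$ and positive radius. Every range with $0<\ell^-<|x-x'|<\ell^+$ is produced by some elbow. Ranges will only be subject to strict inequalities, so each elbow can be chosen in an open set.

Let $\mathcal T$ be the set of the $N!$ simplices $\{1\geq x_{i_1}\geq\dots\geq x_{i_N}\geq0\}$. Their integer translates triangulate $\RR^N$. For $T\in\mathcal T$ let $z_0=0,z_1,\dots,z_N$ be its vertices and $b_T$ its barycenter. The segment $[0,b_T]$ is the \emph{string} of $T$, and we write $\psi_T:=\psi_{b_T}$. If $v$ is defined on the vertices of $T$, then $\nabla_Tv$ is the gradient of its affine interpolation. We fix the following data, in this order.

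\begin{enumerate}
\item[(i)] A number $\Lambda$ larger than all the $|A_jz_i|$.
\item[(ii)] Pairwise nonparallel unit vectors $f_{T,j}$, for $T\in\mathcal T$ and $1\leq j\leq J$. If $N\geq3$ we also require that the span of $f_{T,j}$ and $f_{T',j}$ contain no nonzero vector of $A_j\ZZ^N$, for all $T,T',j$. A generic choice has these properties.
\item[(iii)] A small number $\kappa>0$. Using Lemma \ref{String}(a), define $t_{T,j}>|b_T|$ and $\tau_{T,j}$ by
\begin{equation}\label{tj}
\kappa\psi_T(t_{T,j})=\frac{g(A_j)+2\eps}{N!},\qquad\tau_{T,j}:=b_T-t_{T,j}f_{T,j}\qquad(1\leq j\leq J),
\end{equation}
and put $\tau_{T,0}:=0$. As $\kappa\to0$ all the $t_{T,j}$ tend to $\infty$. So we can arrange that
\begin{equation}\label{sep}
|\tau_{T,j}-\tau_{T,j'}|>2\Lambda+3\quad\hbox{for }0\leq j<j'\leq J.
\end{equation}
Let $c_\kappa$ be the radius of the $(N-1)$-dimensional ball of measure $\kappa$. We take $\kappa$ so small that $c_\kappa<1/2$ and that the cones $\{sb_T/|b_T|+y:0<s\leq|b_T|,\ y\perp b_T,\ |y|\leq2c_\kappa s\}$ lie in the interiors of their simplices.
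\item[(iv)] A small number $r\in]0,1[$ such that $t_{T,j}>2r$ and
\begin{equation}\label{r1}
\kappa\psi_T(t_{T,j}-2r)\geq\frac{g(A_j)+\eps}{N!}\qquad(1\leq j\leq J),
\end{equation}
and such that, for $0\leq j\leq J$ and every $\tau\in\RR^N$,
\begin{equation}\label{r2}
\max_i|y(z_i)-\tau-A_jz_i|<r\quad\hbox{implies}\quad g(\nabla_Ty)\leq g(A_j)+\eps.
\end{equation}
\end{enumerate}

We now describe the linkage of $T$, and write $\tau_j$ for $\tau_{T,j}$. The \emph{sites} of the vertex $z_i$ are the points of
$$
S_i:=\{\tau_j+A_jz_i:0\leq j\leq J\}.
$$
Note that $z_i\in S_i$. Choose $M$ with $S_i\subset B_M(0)$ for all $i$. Choose a point $b_i^0\in B_1(0)\setminus S_i$ and a finite set $P_i$ of points at distance more than $r/2$ from $S_i$ such that
\begin{equation}\label{cover}
\big\{y:|y|\leq M+4,\ \dist(y,S_i)\geq r\big\}\subset\bigcup_{b\in P_i}B_{r/4}(b).
\end{equation}
These properties survive small perturbations of $b_i^0$ and of the points of $P_i$. The \emph{template} of $T$ is the body made of $b_T$, of the points $b_i^0$ and of the sets $P_i$, for $0\leq i\leq N$. We add two kinds of links.
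\begin{itemize}
\item For $1\leq i\leq N$, a link between $0$ and $z_i$, called a \emph{cable}, with
$$
0<\ell^-<\min_j|A_jz_i|\quad\hbox{and}\quad\max_j|A_jz_i|<\ell^+<\Lambda.
$$
\item For $0\leq i\leq N$ and $b\in\{b_i^0\}\cup P_i$, a link between $z_i$ and $b$ with
$$
0<\ell^-<\min_{y\in S_i}|y-b|\quad\hbox{and}\quad\max_{y\in S_i}|y-b|<\ell^+.
$$
We also require $\ell^+<M+2$ if $b=b_i^0$, and $\ell^->r/2$ if $b\in P_i$.
\end{itemize}
The string is not part of the linkage.

For $0\leq j\leq J$ define the \emph{state} $v_j$ by
$$
v_j(z_i):=A_jz_i,\qquad v_j(b):=b-\tau_j\ \hbox{ on the template}.
$$
The two ends of every link are then at a distance strictly inside its range. So $v_j$ extends to the elbows as a $0$-realization. We take $v_0$ to be the identity. For $j\geq1$ the ends of the string are sent to $0$ and $t_{T,j}f_{T,j}$. The next lemma says that every realization is close to one of these states on the vertices.

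\begin{lemma}\label{Table}
Let $v$ be an $\eta$-realization of the linkage of $T$. Then $|\nabla_Tv|\leq C(1+\eta)$, with $C$ independent of $v$ and $\eta$. If $\eta\leq r/20$, there is $j\in\{0,\dots,J\}$ such that
$$
g(\nabla_Tv)\leq g(A_j)+\eps\qquad\hbox{and, if }j\geq1,\qquad|v(b_T)-v(0)|\geq t_{T,j}-r-\eta.
$$
\end{lemma}

\begin{proof}[\bf Proof of Lemma \ref{Table}]
The first claim is \eqref{link} for the cables. Assume $\eta\leq r/20$. Let $\rho$ be the rigid motion of the template and put $y(z_i):=\rho^{-1}(v(z_i))$. By \eqref{link}, for each link between $z_i$ and a joint $b$ of the template,
$$
\ell^--5\eta\leq|y(z_i)-b|\leq\ell^++5\eta.
$$
Taking $b=b_i^0$ gives $|y(z_i)|\leq M+4$. Taking $b\in P_i$ gives $|y(z_i)-b|>r/4$. By \eqref{cover} there is an index $j_i$ such that
$$
|y(z_i)-\tau_{j_i}-A_{j_i}z_i|<r.
$$
The cables give $|y(z_i)-y(0)|\leq\Lambda+4\eta$. Hence $|\tau_{j_i}-\tau_{j_0}|\leq2\Lambda+2r+4\eta<2\Lambda+3$, and by \eqref{sep} all the $j_i$ are equal to one index $j$. Since $g$ is frame-indifferent, \eqref{r2} yields $g(\nabla_Tv)=g(\nabla_Ty)\leq g(A_j)+\eps$. Finally, if $j\geq1$,
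$$
|v(b_T)-v(0)|\geq|b_T-y(0)|-\eta\geq|b_T-\tau_j|-r-\eta=t_{T,j}-r-\eta.\qedhere
$$
\end{proof}

\medskip

\paragraph{\bf Step 2: placing the linkages in space}
The linkage and the string of $T+z$, for $z\in\ZZ^N$, are the translates of those of $T$. The points of $\ZZ^N$, called \emph{nodes}, are the only joints that different simplices share. The states are extended by $v_j(x+z):=v_j(x)+A_jz$, which is consistent at the nodes.

To each body $\beta$ we shall attach a polygonal tree whose leaves are the joints of $\beta$, and which has at least one inner vertex. The trees and the strings, with all their translates, form a graph, in which they are connected through their common joints. For each state $j$ we fix rigid motions $\rho_{\beta,j}$ that agree with $v_j$ on $\beta$, compatibly with translations. We take the identity if $j=0$, and the translation by $-\tau_{T,j}$ for the template of $T\in\mathcal T$. The graph \emph{in state $j$} is obtained by moving each tree by $\rho_{\beta,j}$ and replacing each string by the segment between the images of its ends.

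\begin{lemma}\label{Place}
The joints, the states and the trees can be chosen so that the graph is embedded in $\RR^N$ in state $0$ and, if $N\geq3$, in every state.
\end{lemma}

\begin{proof}[\bf Proof of Lemma \ref{Place}]
Only state $0$ is considered when $N=2$. The nodes and the strings are embedded in state $0$, because each string lies inside its own simplex except for its first point. They are embedded in the other states by (ii).

We choose the remaining joints one at a time, each together with its translates. A joint of a template ranges over an open set, and in each state it has to avoid countably many points and segments. The same holds for an elbow in state $0$. In a state $j\geq1$, with $N\geq3$, an elbow ranges over a sphere of dimension at least $1$, which meets each segment in at most two points. So all the joints can be taken distinct and off the strings, in every state considered. It remains to choose the trees.

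\emph{The case $N\geq3$.} Give each body $\beta$ a center $c$, and join $c$ to each joint $x$ of $\beta$ by two segments $[x,m]$ and $[m,c]$. We choose all the centers first, and then the points $m$, one at a time. Let $x',c',m'$ denote the images of $x,c,m$ under $\rho_{\beta,j}$. For every $j$ we require the following.
\begin{itemize}
\item The point $c'$ avoids everything already placed, and $c'-x'$ is not parallel to a nonzero vector of $A_j\ZZ^N$.
\item The point $m'$ lies neither in the affine span of $x'$ and an already placed point or segment, nor in the analogous span with $c'$ in place of $x'$.
\item The vectors $m'-x'$, $c'-x'$ and $z$ are linearly independent for every $z\in A_j\ZZ^N\setminus\{0\}$.
\end{itemize}
Each choice has to avoid countably many affine subspaces of dimension at most $2$, so it can be made. By the second condition, the new path meets the earlier ones only at its ends. By the third, it is simple and disjoint from its own translates.

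\emph{The case $N=2$.} We use the fact that a planar graph can be drawn with prescribed vertex positions (compare \cite{PW}). Take each template tree to be a star. The graph of a triangle $T$ then consists of the two cables, and of paths from the center of the star to the vertices of $T$. There is one path for each of the other links, and one path through $b_T$ which ends with the string. This graph has a polygonal drawing inside $T$ which meets $\partial T$ only at the vertices and keeps the string in place: draw the cables along two sides of $T$, and the paths as three fans. Repeat the drawing periodically. The joints other than the nodes and the points $b_T+z$ now occupy provisional positions, which we may assume to differ, modulo $\ZZ^2$, from all the prescribed ones.

Move these joints to their prescribed positions one at a time. The complement in $\RR^2$ of the strings and of the current positions of the other joints is connected. So the joint can be pushed to its destination along a polygonal path in this complement. The push is a finite composition of piecewise affine homeomorphisms, each supported in a small disc and its integer translates. The final homeomorphism of $\RR^2$ commutes with $\ZZ^2$ and fixes the strings. It carries the drawing to the required trees.
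\end{proof}

\medskip

\paragraph{\bf Step 3: the elastic body}
Let $\theta>0$. The \emph{solid} of a tree is defined as follows. Put a closed ball of radius $\theta$ at each inner vertex, and of radius $0$ at each leaf. For each edge take the interior of the convex hull of the two balls at its ends, and form the union over all edges. A solid satisfies the hypothesis of Lemma \ref{Rig}. Near each leaf it is a circular cone, and we call the leaf a \emph{tip}. A \emph{spindle} is the solid of a segment, with the midpoint as inner vertex.

For $j\geq1$ and $T\in\mathcal T$, apply Lemma \ref{String}(c) with $t=t_{T,j}$ and $f=f_{T,j}$. By \eqref{tj} we can obtain
\begin{equation}\label{stringup}
\kappa\big(\ell_1W(\xi_1)+\ell_2W(\xi_2)\big)\leq\frac{g(A_j)+3\eps}{N!}.
\end{equation}
Cut the string into consecutive segments of lengths $\ell_1$ and $\ell_2$, and take their two spindles. Let $\Sigma_j$ be the union of the closures of these spindles, of their translates, and of the solids of all the bodies. Define $u_j$ on $\Sigma_j$ as follows. It equals $\rho_{\beta,j}$ on the solid of $\beta$. On the two spindles it is affine with gradients $\xi_1$ and $\xi_2$, and it maps $[0,b_T]$ bijectively onto $[0,t_{T,j}f_{T,j}]$. It satisfies $u_j(x+z)=u_j(x)+A_jz$.

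By Lemma \ref{Place} we can fix $\theta$ so small that the closed pieces of each $\Sigma_j$ meet only at common tips. Near a tip they are cones with no ray in common. Thus $u_j$ is well defined. Under \eqref{H3} the matrices $\xi_1,\xi_2$ have positive determinant by \eqref{stringup}. In that case $N\geq3$, and we take $\theta$ so small that the images of the pieces also meet only at the images of common tips. Then $u_j$ is injective on $\Sigma_j$. We let $u_0$ be the identity of $\RR^N$.

All these objects are now fixed, and the constants $C$ below may depend on them. One small parameter $\sigma>0$ remains. Define the \emph{rod} of $T\in\mathcal T$ by
$$
Z_T:=\Big\{s\frac{b_T}{|b_T|}+y:\frac\sigma2<s<|b_T|-\frac\sigma2,\ y\perp b_T,\ |y|<c_\kappa\sigma\Big\},
$$
and $Z_{T+z}:=Z_T+z$. Its cross-section has measure $\kappa\sigma^{N-1}$. By (iii) the rods are pairwise disjoint, and the end faces of $Z_T$ lie in $B_\sigma(0)$ and $B_\sigma(b_T)$. We set
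$$
\lambda:=\sigma^{1-N},
$$
and we let $D$ be the union of the solids of all the bodies, of all the rods, and of the balls $B_\sigma(x)$ centered at all the joints. This set is open and periodic. It is connected, because the cables join neighboring nodes and every other piece is attached to a node. With this value of $\lambda$, the solids become rigid as $\sigma\to0$, the balls become free pivots, and the rods keep a stiffness of order one.

\medskip

\paragraph{\bf Step 4: the lower bound}
Let $u\in\mathcal A_k(D,\xi)$ be such that
$$
E:=\frac\lambda{k^N}\int_{D\cap kY}W(\nabla u)dx<\infty.
$$
For each joint $x$ put $v(x):=\fint_{B_\sigma(x)}u$. For each simplex $T$ of the triangulation let $R_T:=\lambda\int_{Z_T}W(\nabla u)dx$. Let $F_T$ be $\lambda$ times the sum of the integrals of $W(\nabla u)$ over the solids of the bodies of $T$ and over the balls at the joints of $T$. The rods are disjoint and the other sets have bounded overlap. So, summing over the simplices contained in $[0,k]^N$ and using periodicity,
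\begin{equation}\label{sums}
\frac1{k^N}\sum_TR_T\leq E\quad\hbox{and}\quad\frac1{k^N}\sum_TF_T\leq CE.
\end{equation}

Fix $T$; by translation we may assume $T\in\mathcal T$. Let $x$ be one of its joints. By \eqref{H1},
$$
\fint_{B_\sigma(x)}|\nabla u|^pdx\leq C\sigma^{-1}(1+F_T).
$$
Let $G$ be the solid of a body of $T$ with tip $x$. The cone $G\cap B_\sigma(x)$ fills a fixed fraction of the ball. By the scaled Poincar\'e and trace inequalities in the ball, the mean value of $u$ on this cone differs from $v(x)$ by at most $C\sigma^{1-1/p}(1+F_T)^{1/p}$. If $x\in\{0,b_T\}$, the same bound holds for the mean value on the end face of $Z_T$ in $B_\sigma(x)$. Moreover, Lemma \ref{Rig}, \eqref{H1} and H\"older's inequality give a rigid motion $\rho$, depending on $G$ but not on the tip, such that
$$
\fint_{G\cap B_\sigma(x)}|u-\rho|\leq C\sigma^{-N/q}\big(\sigma^{N-1}F_T\big)^{1/p}.
$$
Also $|\rho-\rho(x)|\leq\sigma$ on the ball. Put $\gamma:=\min\{1-\frac1p,\frac{N-1}p-\frac Nq\}$, which is positive by \eqref{q}. For a suitable $C$ and
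$$
\eta:=C\sigma^\gamma(1+F_T)^{1/p},
$$
we have shown that $v$ is an $\eta$-realization of the linkage of $T$. In addition, the mean values of $u$ on the two end faces of $Z_T$ are within $\eta$ of $v(0)$ and $v(b_T)$.

We claim that
\begin{equation}\label{one}
g(\nabla_Tv)\leq N!\,R_T+\eps+C\sigma^{\gamma p}(1+F_T).
\end{equation}
If $\eta>r/20$, then Lemma \ref{Table} and the growth of $g$ give $g(\nabla_Tv)\leq C(1+\eta^p)\leq C\eta^p$, and \eqref{one} follows. If $\eta\leq r/20$, take the index $j$ given by Lemma \ref{Table}. When $j=0$ we have $g(\nabla_Tv)\leq g(I)+\eps=\eps$. When $j\geq1$, the mean values on the end faces differ by at least $t_{T,j}-r-3\eta\geq t_{T,j}-2r$. Lemma \ref{String}(b) and \eqref{r1} then give
$$
N!\,R_T\geq N!\,\kappa\psi_T(t_{T,j}-2r)\geq g(A_j)+\eps\geq g(\nabla_Tv).
$$
This proves \eqref{one}.

The piecewise affine interpolation of $v|_{\ZZ^N}$ differs from $x\mapsto\xi x$ by a $k\ZZ^N$-periodic Lipschitz map. By quasiconvexity, \eqref{one} and \eqref{sums},
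$$
g(\xi)\leq\frac1{N!\,k^N}\sum_Tg(\nabla_Tv)\leq E+\eps+C\sigma^{\gamma p}(1+E).
$$
The constant $C$ does not depend on $u$, $k$, $\xi$ or $\sigma$. Assertion (a) of Theorem \ref{Real} follows for all small $\sigma$.

\medskip

\paragraph{\bf Step 5: the upper bound}
The map $u_0$ has zero energy, so let $j\geq1$. We extend $u_j$ in a way that does not depend on $\sigma$.

Assume first \eqref{H2}. The map $u_j$ is affine on each piece of $\Sigma_j$. If $y$ and $y'$ belong to two different pieces and are near a common tip $x$, then $|y-x|+|x-y'|\leq C|y-y'|$, since the two cones have no ray in common. Hence $u_j(x)-A_jx$ defines a Lipschitz map on the image of $\Sigma_j$ in the torus $\RR^N/\ZZ^N$. By McShane's theorem it extends to the whole torus. This gives a Lipschitz map $u_j\in\mathcal A_1(\RR^N,A_j)$, and $W(\nabla u_j)$ is bounded.

Assume now \eqref{H3} and $N\geq3$. Choose $\sigma_1>0$ so that the balls $B_{\sigma_1}(x)$ centered at the tips of $\Sigma_j$ are disjoint and meet $\Sigma_j$ only in the cones with vertex $x$. At each tip, Lemma \ref{Joint} gives a homeomorphism $H_x$ such that $u_j(y)=u_j(x)+H_x(y-x)$ on these cones. We choose $H_x$ periodically in $x$, and use the same formula to define $u_j$ on $B_{\sigma_0}(x)$, where $\sigma_0<\sigma_1$. The set $u_j(\Sigma_j\setminus B_{\sigma_1}(x))$ is closed and does not contain $u_j(x)$. So for small $\sigma_0$ it is disjoint from $u_j(B_{\sigma_0}(x))$, and the images of these balls are pairwise disjoint. Let $U_j$ be the union of the solids, the spindles and the balls $B_{\sigma_0}(x)$. On this open set $u_j$ is injective and locally bi-Lipschitz. Its gradient stays in a compact subset of $\{\det>0\}$, so $W(\nabla u_j)$ is again bounded.

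Each rod is contained in its two spindles, apart from points within distance $C\sigma$ of their three tips. In particular, in the second case $D\subset U_j$ for small $\sigma$. In both cases $W(\nabla u_j)=0$ on the solids of the bodies. The balls and the exceptional parts of the rods have volume at most $C\sigma^N$ per period. Using \eqref{stringup} for the $N!$ rods of one period, we get
$$
\lambda\int_{D\cap Y}W(\nabla u_j)dx\leq g(A_j)+3\eps+C\sigma.
$$
Assertion (b) follows for small $\sigma$, and Theorem \ref{Real} is proved. \qed

\section{Proof of the closure theorems}

\begin{proof}[\bf Proof of Theorem \ref{Closure}]
For a two-phase coefficient $a$, the function $(aW)_{\rm hom}$ is quasiconvex by Theorem \ref{BM}. By \eqref{cell} it is nonnegative and frame-indifferent, and it vanishes at $I$. The set $\mathcal Q$ is closed under locally uniform convergence, so (a) implies (b).

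Conversely, let $g\in\mathcal Q$, $R\geq|I|$ and $\eps\in]0,1[$. By Lemma \ref{Trunc} we may assume that $g\leq C(1+|\xi|^p)$. Cover $\{|\xi|\leq R\}$ by finitely many boxes of a coordinate grid, so fine that $g$ oscillates by at most $\eps$ on each box. After a generic translation of the grid, the vertices $A_1,\dots,A_J$ of these boxes are invertible. Take $D$, $\lambda$ and $u_j$ from Theorem \ref{Real}. Set $a:=\lambda$ on $D$ and $a:=\alpha$ elsewhere, where $\alpha>0$ is so small that $\alpha\int_YW(\nabla u_j)dx\leq\eps$ for all $j$.

Then $(aW)_{\rm hom}\geq\lambda W_D$ and $(aW)_{\rm hom}(A_j)\leq g(A_j)+5\eps$. The function $(aW)_{\rm hom}$ is convex in each entry, so its maximum on a box is attained at a vertex. Therefore
\begin{equation}\label{two}
(aW)_{\rm hom}\geq\frac{g-2\eps}{1+\eps}\ \hbox{ on }\MM\qquad\hbox{and}\qquad(aW)_{\rm hom}\leq g+6\eps\ \hbox{ on }\{|\xi|\leq R\}.
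\end{equation}
It remains to let $\eps\to0$ for fixed $R$, and then $R\to\infty$.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{Gamma}]
Lemma \ref{Trunc} is not needed here, so there are $a_n$ satisfying \eqref{two} with $\eps=\eps_n\to0$ and $R=R_n\to\infty$. Put
$$
F_n(u):=\int_\Omega(a_nW)_{\rm hom}(\nabla u)dx\quad\hbox{and}\quad F(u):=\int_\Omega g(\nabla u)dx.
$$
The functional $F$ is lower semicontinuous in $L^p$ (see \cite{AF}). So the first inequality in \eqref{two} gives $\Gamma$-$\liminf F_n\geq F$. The second gives $\limsup F_n(u)\leq F(u)$ for Lipschitz $u$. Since such maps are dense in $W^{1,p}$ and $F$ is continuous there, $F_n$ $\Gamma$-converges to $F$.

For a functional $G$ on $L^p(\Omega;\RR^N)$ and an integer $m\geq1$, define the $m$-Lipschitz function $G^m(u):=\inf_w\{G(w)+m\|u-w\|_{L^p}\}$. Let $E_{n,t}$ be the functional \eqref{Et} with $L=a_nW$. The family $\{F_n\}_n$ is bounded below by a common coercive functional of the gradient, and so is $\{E_{n,t}\}_t$ for fixed $n$. By Rellich's theorem and the convergence of minima, $F_n^m\to F^m$ pointwise. Likewise, by Theorem \ref{BM}, $E_{n,t}^m\to F_n^m$ pointwise as $t\to\infty$.

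Take a dense sequence $(w_i)$ in $L^p$. Choose $t_n\geq n$ such that $|E^m_{n,t_n}(w_i)-F^m_n(w_i)|\leq1/n$ for $i,m\leq n$. Then $E^m_{n,t_n}\to F^m$ pointwise for every $m$. For any sequence of nonnegative functionals $G_n$, the lower and upper $\Gamma$-limits are $\sup_m\liminf_nG_n^m$ and $\sup_m\limsup_nG_n^m$ (see \cite[Chapter 9]{DM}). Since $\sup_mF^m=F$, the result follows.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{Poly}]
We first check \eqref{H1} for the function $W$ in \eqref{Wp}; condition \eqref{H2} is clear. Put $t:=|\xi|/\sqrt N$. Then $\det\xi\leq t^N$, with equality only on $tSO(N)$. Moreover $\frac Npt^p-t^N+1-\frac Np\geq0$, with equality only at $t=1$. So $W\geq0$, and its zero set is $SO(N)$. For symmetric $S$,
$$
W(I+S)=|S|^2+\frac{p-2-N}{2N}({\rm tr}\,S)^2+O(|S|^3).
$$
The quadratic part is positive definite because $({\rm tr}\,S)^2\leq N|S|^2$ and $p>N$. Since $p>2$ and $W$ grows like $|\xi|^p$, \eqref{H1} follows.

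Let $g\geq0$ be quasiconvex. Adding a small multiple of $|\xi|^p$, we may assume that $g$ attains its minimum. Translations of the variable $\xi$ and the addition of a constant preserve polyconvexity and commute with \eqref{cell}. So we may assume that $\min g=g(I)=0$. By Lemma \ref{Trunc} we may also assume that $g\leq C(1+|\xi|^p)$.

Carry out the construction of Section 4 for this $g$, with the matrices $A_j$ used in the proof of Theorem \ref{Closure}. Let $D'\subset D$ be the union of the solids of the templates, and set
$$
L(x,\xi):=\begin{cases}\lambda W(\xi)+\lambda|\xi-I|^p&\hbox{if }x\in D',\\ \lambda W(\xi)&\hbox{if }x\in D\setminus D',\\ \alpha W(\xi)&\hbox{if }x\notin D.\end{cases}
$$
This integrand is polyconvex and has $p$-growth. The maps $u_j$ translate the templates, so the new term vanishes on them and Step 5 is unchanged.

In Step 4, include the new term in $E$ and in $F_T$. By the second inequality of Lemma \ref{Rig}, the rigid motion of each template can then be taken to be a translation. The frame indifference of $g$ was used only for the equality $g(\nabla_Tv)=g(\nabla_Ty)$ in Lemma \ref{Table}, and now $\nabla_Tv=\nabla_Ty$. Hence the lower bound holds as well. For small $\sigma$ and then small $\alpha$ we obtain \eqref{two} with $L_{\rm hom}$ in place of $(aW)_{\rm hom}$, which proves the theorem.
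\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{Porous}]
The maximum of finitely many elements of $\mathcal Q$ belongs to $\mathcal Q$. Together with Lemma \ref{Trunc}, this gives $\tilde g\in\mathcal Q$ with $\tilde g\leq C(1+|\xi|^p)$ and $|\tilde g(A_j)-g(A_j)|\leq\eps/2$ for all $j$. Apply Theorem \ref{Real} to $\tilde g$, with a number $\eps'$ in place of $\eps$. The maps $u_j$ are injective and locally bi-Lipschitz, so
$$
\frac{\tilde g(A_j)-2\eps'}{1+\eps'}\leq\lambda W_D(A_j)\leq\lambda W_D^{\rm inj}(A_j)\leq\tilde g(A_j)+4\eps'.
$$
The theorem follows by taking $\eps'$ small.
\end{proof}

\end{document}
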